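\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumerate}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The $k$-th Hessian type equation]{The $k$-th Hessian type equation on almost Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the second order estimate for all admissible solutions of the $k$-th Hessian type equation, $2\le k\le n$, on a compact almost Hermitian manifold. The right hand side may depend on the gradient in an arbitrary way, and only its $C^1$ norm enters the estimate.
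\end{abstract}
\maketitle

\section{Introduction}

On a compact K\"ahler manifold $(M,\omega)$ of complex dimension $n$, the $k$-th complex Hessian equation
\begin{equation*}
(\omega+\ddbar\vp)^{k}\wedge\omega^{n-k}=e^{F}\omega^{n},\qquad \omega+\ddbar\vp\in\Gamma_{k}(M),
\end{equation*}
links the Poisson equation to the complex Monge-Amp\`ere equation (the cone $\Gamma_k(M)$ is recalled in Section 2). For a suitably normalized $F\in C^\infty(M)$, it was solved by Dinew-Ko{\l}odziej \cite{DK} on the basis of the second order estimate of Hou-Ma-Wu \cite{HMW}. The Hermitian case is due to Sz\'ekelyhidi \cite{Sze} and Zhang \cite{Zha}. The almost Hermitian case is due to Chu-Tosatti-Weinkove \cite{CTW} for $k=n$ and to Chu-Huang-Zhang \cite{CHZ21} for all $k$; see Huang-Zhang \cite{HZ} for gradient terms on the left hand side.

In geometric problems $F$ may also depend on $\vp$ and $\partial\vp$. This happens, with $k=2$, in the reduction of the Strominger system found by Fu-Yau \cite{FY}. Motivated by that example, Chu-Huang-Zhu \cite{CHZ17} proved the second order estimate for $k=2$ and general $F(x,\partial\vp,\vp)$ on almost Hermitian manifolds, and left the case $k>2$ open.

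In this paper we treat every $k$. Let $(M,\omega,J)$ be a compact almost Hermitian manifold of real dimension $2n$, without boundary, with Riemannian metric $g$ and Levi-Civita connection $\nabla$. We study
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\tilde\omega^{k}\wedge\omega^{n-k}=e^{F(x,\partial\vp,\vp)}\omega^{n},\\[1mm]
\tilde\omega=\chi(x,\vp)+\Xi(d\vp)+\ddbar\vp\in\Gamma_{k}(M).
\end{array}\right.
\end{equation}
Here $\chi(x,\vp)$ is a real $(1,1)$-form, $\Xi$ is a linear bundle map from $T^*M$ to the real $(1,1)$-forms, and all the data are smooth.

\begin{theorem}\label{main}
Let $2\le k\le n$, and assume that $\chi-\ve_0\omega$ lies in the closure of $\Gamma_k(M)$ for some $\ve_0>0$. Then every smooth solution $\vp$ of \eqref{eq} satisfies
\begin{equation*}
\sup_{M}|\nabla^{2}\vp|_{g}\le C,
\end{equation*}
where $C$ depends only on $\ve_0$, $\|\vp\|_{C^1}$, $\|F\|_{C^1}$, $\|\chi\|_{C^2}$, $\|\Xi\|_{C^2}$ and $(M,\omega,J)$.
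\end{theorem}

The norms of $F$ and $\chi$ are taken on the set where the variables $\vp$ and $\partial\vp$ have size at most $\|\vp\|_{C^1}+1$. The assumption on $\chi$ holds if $\chi\ge\ve_0\omega$. Thus Theorem \ref{main} contains the theorem of \cite{CHZ17}, and it replaces $\|F\|_{C^2}$ there by $\|F\|_{C^1}$.

For $2<k<n$ and general $F$, the earlier estimates require an integrable $J$ and some extra convexity of the solution. Phong-Picard-Zhang \cite{PPZ} and Dong-Li \cite{DL} assume $\tilde\omega>0$, Dong \cite{Dong} assumes $\tilde\omega\in\Gamma_{k+1}(M)$, and Chen-Tu-Xiang \cite{CTX} assume that $\tilde\omega$ is bounded from below. The most general result known to us is that of Dong-Zhang \cite{DZ}, where the eigenvalues of $\tilde\omega$ satisfy $\eta_{\min}>-\delta\eta_{\max}$ for a small $\delta$. They state the estimate in the whole cone $\Gamma_k$ as an open problem. Theorem \ref{main} solves this problem, and it appears to be new even on a flat torus. When $J$ is integrable and $F=F(x)$, Jin-Liu-Zhang \cite{JLZ} need only a H\"older norm of $F$. For \eqref{eq}, no H\"older bound for $F(x,\partial\vp,\vp)$ is available in advance.

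The real equation is a special case of \eqref{eq}.

\begin{corollary}\label{real}
Let $(M',g')$ be a closed Riemannian manifold of dimension $m$, and let $2\le k\le m$. Let $\chi(x,u)$ be a symmetric $2$-tensor such that the eigenvalues of $\chi-\ve_0g'$ lie in $\ol\Gamma_k$, where $\ve_0>0$. If $u$ is a smooth solution of
\[
\sigma_k(\chi(x,u)+\nabla^2u)=e^{F(x,du,u)}
\]
and the eigenvalues of $\chi+\nabla^2u$ lie in $\Gamma_k$, then $|\nabla^2u|\le C$, where $C$ depends only on $\ve_0$, $\|u\|_{C^1}$, $\|F\|_{C^1}$, $\|\chi\|_{C^2}$ and $(M',g')$.
\end{corollary}

For hypersurfaces and Euclidean domains, estimates of this kind were proved by Guan-Ren-Wang \cite{GRW} for $k=2$, by Ren-Wang \cite{RW1,RW2} for $k=m-1,m-2$, and recently by Yan \cite{Yan} for $k\ge m/2$ (see also Yang \cite{Yang}). We know of no earlier estimate for all admissible solutions when $3\le k<m/2$. Hypersurfaces and boundary value problems are not treated here.

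The dependence of $F$ on $\partial\vp$ forces one to weight the Hessian by a factor like $e^{N|\partial\vp|^2}$ with $N$ large, as in \cite{GRW,PPZ}. This creates bad terms of order $N^2$. In the works above they are controlled by a pointwise concavity inequality for $\sigma_k$, which is the source of the restrictions on $k$ or on the solution. We argue differently. The weighted Hessian bound defines a length scale at each point. We show that, well beyond this scale, $\vp$ exceeds its tangent plane with a slope of at most $N^{-1-\ve}$. This comes from a three-point maximum principle in which the position of the middle point on the chord is a free variable. Since the slope is much smaller than $N^{-1}$, a localized substitute for $|\partial\vp|^2$ can be added to the test function with a coefficient much larger than $N^2$. It controls the directions in which the Hessian is large. The other directions are handled by a unitary rotation. The equation is differentiated only once.

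Several ingredients are borrowed. Maximum principles with two or three points are classical, see Ishii-Lions \cite{IL}. Our two-point function is the analogue of the one used for non-collapsing by Andrews-Langford-McCoy \cite{ALM}, and Hung-Liu-Trudinger \cite{HLT} recently applied a three-point maximum principle to interior estimates for the quadratic Hessian equation. Working with the real Hessian in the almost Hermitian setting is an idea of \cite{CTW}. The rotation in Section 5 is a finite difference form of the splitting of indices in \cite{HMW,Sze,CM,CHZ21}.

Section 2 fixes the notation and introduces the weight and the two-point function $E$. In Section 3 we apply the linearized operator to $E$. Section 4 contains the three-point estimate. In Section 5 we estimate $E$ and prove Theorem \ref{main} and Corollary \ref{real}. An algebraic lemma is proved in Section 6.

\section{Preliminaries}

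The letters $C$ and $c$ denote positive constants depending only on the quantities listed in Theorem \ref{main}. We call them uniform, and $O(\cdot)$ always refers to uniform constants. A constant $C_A$ may also depend on the parameter $A$ introduced below.

\subsection{$\Gamma_k(M)$-space}
Let $\sigma_j$ be the elementary symmetric functions on $\mathbb R^n$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. A real $(1,1)$-form belongs to $\Gamma_k(M)$ if its eigenvalues with respect to $\omega$ lie in $\Gamma_k$ everywhere. Write $(\eta|i)$ for $\eta$ with its $i$-th entry removed. We use the following standard facts (see \cite{CNS,HS,HMW}). The cone $\Gamma_k$ is convex and is a component of $\{\sigma_k>0\}$. The functions $\log\sigma_k$ and $\log(\sigma_k/\sigma_1)$ are concave on the convex cone of Hermitian matrices with eigenvalues in $\Gamma_k$. If $\eta\in\Gamma_k$ and $\eta_1\ge\dots\ge\eta_n$, then $(\eta|i)\in\Gamma_{k-1}$, $|\eta|\le\sigma_1(\eta)$, and
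\begin{equation}\label{standard}
\frac{k\sigma_k}{n\eta_1}\le\sigma_{k-1}(\eta|1)\le\dots\le\sigma_{k-1}(\eta|n),\qquad
\sum_i\sigma_{k-1}(\eta|i)\ge c\,\sigma_k^{1-\frac1k}.
\end{equation}

We work with real matrices. Fix $x_0\in M$. Choose normal coordinates centered at $x_0$ in which $J(x_0)$ is the standard matrix $J$, that is $J\partial_{2i-1}=\partial_{2i}$, and in which $\tilde\omega(x_0)$ is diagonal with eigenvalues $\eta_1\ge\dots\ge\eta_n$. Greek indices run from $1$ to $2n$. For a matrix $Y$, we write $Y_\alpha$ for its $\alpha$-th column, $Y[\xi]=\xi\cdot Y\xi$, and
\[
Y^J=\tfrac12(Y-JYJ).
\]
We use the Hilbert-Schmidt product $\langle\cdot,\cdot\rangle$ and put $\xi\otimes\xi'=\xi\xi'^T$. If $Y$ is symmetric, then $Y^J$ is a Hermitian matrix on $\mathbb C^n$, with eigenvalues $\eta(Y)\in\mathbb R^n$, and $\tr Y=2\sigma_1(\eta(Y))$. We call $Y$ admissible if $\eta(Y)\in\Gamma_k$, and then put
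\[
\Phi(Y)=\log\sigma_k(\eta(Y)).
\]
The function $\Phi$ is concave. Moreover $\Phi(U^TYU)=\Phi(Y)$ if $U$ is unitary, which means orthogonal and commuting with $J$.

On a ball of uniform radius $r_0$, choose a matrix function $e(x)$ with uniformly bounded derivatives, whose columns are $g$-orthonormal, such that $J(x)e(x)=e(x)J$ and $e(0)=\Id$. Then
\[
e(x)=\Id+\Omega(x)+O(|x|^2),
\]
where $\Omega(x)$ is skew-symmetric and linear in $x$. In any unitary frame $\{\mathbf e_i\}$, we have $\vp_{i\ol j}=\mathbf e_i\ol{\mathbf e}_j\vp-[\mathbf e_i,\ol{\mathbf e}_j]^{(0,1)}\vp$ (see \cite{CTW}). Hence $\tilde\omega(x)$ is represented by $X(x)^J$, where
\[
X(x)=e^T(D^2\vp)\,e+P(x),\qquad P(x)=b^\gamma(x)\vp_\gamma+\chi(x,\vp).
\]
Here $D$ denotes coordinate derivatives, and the symmetric matrices $b^\gamma$ are uniformly bounded in $C^2$. Equation \eqref{eq} becomes
\begin{equation}\label{eq2}
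\Phi(X(x))=F(x,D\vp,\vp)+\log\tbinom nk .
\end{equation}
Since $\tr X(x)>0$, we have $g^{\alpha\gamma}\vp_{\alpha\gamma}\ge-C$. So at any point of the ball,
\begin{equation}\label{onesided}
D^2\vp\le\lambda\,\Id\ \text{ with }\lambda\ge1\quad\Longrightarrow\quad|D^2\vp|\le C\lambda .
\end{equation}

We denote the values of $D\vp$, $D^2\vp$, $X(x)$, $P(x)$ at $x_0$ by $p$, $H$, $X$, $P$. The gradient $G$ of $\Phi$ at $X$ is the diagonal matrix with entries
\[
G_{2i-1}=G_{2i}=\frac{\sigma_{k-1}(\eta|i)}{2\sigma_k(\eta)},
\]
and $G_1$ is the smallest of them. By homogeneity and concavity, $\langle G,X\rangle=k$, and $\langle G,Y\rangle\ge0$ if $\eta(Y)\in\ol\Gamma_k$. For vectors $\xi$, matrices $T$ and admissible $Y$, put
\begin{gather*}
|\xi|_G^2=\sum_\alpha G_\alpha\xi_\alpha^2,\qquad |T|_G^2=\sum_\alpha G_\alpha|T_\alpha|^2,\qquad \cT=\sum_\alpha G_\alpha,\qquad \cQ=|H|_G^2,\\
\cB(Y)=\langle G,Y-X\rangle-\Phi(Y)+\Phi(X).
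\end{gather*}

\begin{lemma}\label{basic}
We have $\cT\ge c$ and
\begin{equation}\label{G1}
G_1^{-1}\le C|X^J|\le C(1+|H|)\le C(1+\cQ).
\end{equation}
If $Y$ is admissible, then $\cB(Y)\ge0$. If also $\tr Y\le\frac12\tr X$, then $\cB(Y)\ge c$.
\end{lemma}

\begin{proof}
The first assertions follow from \eqref{standard} and $\cQ\ge G_1|H|^2$. The concavity of $\log(\sigma_k/\sigma_1)$ gives $\cB(Y)\ge t-1-\log t$, where $t=\tr Y/\tr X$.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lemma}\label{algebra}
Every admissible $Y$ satisfies
\[
|Y^J|_G^2\le C|Y^J|\left(\langle G,Y\rangle+G_1|Y^J|\right).
\]
\end{lemma}

At $x_0$ we use the linearized operator
\[
Lf=\sum_\alpha G_\alpha f_{\alpha\alpha}+\mathbf d\cdot Df,\qquad \mathbf d^\gamma=\langle G,b^\gamma(0)\rangle-F_{p_\gamma}.
\]
Let $D_v$ be the derivative at $x_0$ in the direction $v\in\mathbb R^{2n}$. Applying it to \eqref{eq2} gives
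\begin{equation}\label{diff}
\begin{split}
&\langle G,D_vD^2\vp\rangle+2\sum_\alpha G_\alpha H_\alpha\cdot\Omega(v)_\alpha+\mathbf d\cdot Hv\\
&\qquad=-\langle G,(D_vb^\gamma)p_\gamma+\chi_x\cdot v+\chi_\vp\,p\cdot v\rangle+O(|v|).
\end{split}
\end{equation}

\subsection{Auxiliary functions}
We first construct the weight.

\begin{lemma}\label{weight}
For each $A\ge2$ there is a smooth function $\Psi$ on $M$, with $1\le\Psi\le C_A$, such that at every $x_0$,
\[
L\Psi\ge\cQ+\cT+\sqrt{A\cT}\,|D\Psi|_G-C_A,\qquad|\Psi_\alpha|\le C_A(1+|H_\alpha|).
\]
\end{lemma}

\begin{proof}
By \eqref{diff} with $v=p$, we have $L|\nabla\vp|^2\ge2\cQ-C\sqrt{\cT\cQ}-C\cT\ge\cQ-C\cT$. Also $L\vp=\langle G,X-\chi\rangle-F_p\cdot p\le C-\ve_0\cT$. So for a large uniform $C_0$, the function $\hat\Psi=|\nabla\vp|^2+C_0(\sup\vp-\vp)$ satisfies $L\hat\Psi\ge\cQ+\cT-C$. Put $\Psi=e^{A\hat\Psi}$. Then $L\Psi=A\Psi(L\hat\Psi+A|D\hat\Psi|_G^2)$, and $\frac12\cT+A|D\hat\Psi|^2_G\ge\sqrt{A\cT}|D\hat\Psi|_G$. The second inequality follows from $D\hat\Psi=2Hp-C_0p$.
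\end{proof}

On $TM$ we consider the two-point function
\[
E(x,v)=\vp(\exp_xv)-\vp(x)-d\vp_x(v).
\]
Given a large number $N$, define
\[
\Lambda=\sup_{v\ne0}\frac{e^{N\Psi(x)}E(x,v)}{|v|^2}.
\]
Letting $v\to0$ and using \eqref{onesided}, we get
\begin{equation}\label{crude}
\sup_M|\nabla^2\vp|\le C\max\{\Lambda,1\}.
\end{equation}
We shall fix $A$ and then $N$, both uniform. \emph{We assume that $\Lambda$ is larger than a sufficiently large constant depending on $A$, $N$ and the data, and derive a contradiction.} The constants $C$, $c$, $C_A$ never depend on $N$ or $\Lambda$. Put
\[
\rho(x)=\frac{e^{N\Psi(x)}}{\Lambda},\qquad \ell(x,v)=\log\frac{|v|}{\rho(x)} .
\]
The length $\rho\le e^{C_AN}/\Lambda$ is as small as we wish in terms of $N$, and
\begin{equation}\label{trivial}
E(x,v)\le e^{\ell}|v|,\qquad |E(x,v)|\le C|v|.
\end{equation}

Let $\avg_rf$ be the mean value of $f$ over $\{|w|\le r\}\subset T_{x_0}M$. For $0<\lambda\le1$, put
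\[
f_\lambda(w)=E(x_0,w)+\lambda^{-1}E(x_0,-\lambda w).
\]

\begin{lemma}\label{mean}
Let $f$ be $E(x_0,\cdot)$ or $f_\lambda$, with positive and negative parts $f^\pm$. For $r\le r_0$,
\[
\avg_rf^-\le\avg_rf^++Cr^2,\qquad\sup_{|w|\le r/2}f\le C\avg_rf^++Cr^2.
\]
\end{lemma}

\begin{proof}
We have $\Delta_g\vp\ge-C$. Writing $\Delta_g$ in divergence form, we see that the Euclidean Laplacian satisfies $\Delta\vp\ge-C+\operatorname{div}\xi$, with $|\xi(x)|\le C|x|^2$. By the divergence theorem, for any ball contained in $\{|w|\le r\}$, the value of $\vp$ at the center is at most its mean value plus $Cr^2$. The same holds for $E(x_0,\cdot)$, which differs from $\vp$ by an affine function, and by scaling it holds for $f_\lambda$. Since $f(0)=0$, both inequalities follow.
\end{proof}

\section{Lower bound of $L_B(E)$}

Let $f(x,y)$ be a function of $x$ and of a further variable $y\in\mathbb R^m$, and let $B$ be an $m\times2n$ matrix. At a point $(0,y)$, define
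\[
D^Bf=\partial_xf+B^T\partial_yf,\qquad L_Bf=\sum_\alpha G_\alpha\,D^2f[(\partial_\alpha,B_\alpha)]+\mathbf d\cdot\partial_xf .
\]
Then $L_Bf\le0$ at a local maximum, $L_B=L$ on functions of $x$, and $L_B\psi(f)=\psi'L_Bf+\psi''|D^Bf|^2_G$. We regard $\partial_x\partial_yf$ as the matrix with columns $\partial_\alpha\partial_yf$, and put $D^B\partial_yf=\partial_x\partial_yf+(\partial_y^2f)B$.

\begin{lemma}\label{vary}
Suppose that $|\partial_y^2f|\le\lambda$ at $(0,y)$. For every $B$ there is a $B'$ such that
\[
L_{B'}f\ge L_Bf+\lambda^{-1}|D^B\partial_yf|_G^2 .
\]
\end{lemma}

\begin{proof}
Take $B'=B+\lambda^{-1}D^B\partial_yf$ and expand.
\end{proof}

We use the coordinates $(x,v)$ induced on $TM$. Fix $v$ with $h=|v|\le r_0$. If $v\neq0$ and $\hat v=v/h$, then the $g$-length of $v$ satisfies, at $(0,v)$,
\begin{equation}\label{logv}
\begin{split}
D^B\log|v|&=h^{-1}B^T\hat v,\\
L_B\log|v|&=h^{-2}\sum_\alpha G_\alpha\left(|B_\alpha|^2-2(B_\alpha\cdot\hat v)^2\right)+O(\cT).
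\end{split}
\end{equation}
Let $q$, $H'$, $X'$, $P'$ be the values of $D\vp$, $D^2\vp$, $X(x)$, $P(x)$ at the point $x=v$. We have $\exp_xv=x+v+\mathbf r(x,v)$, where $\mathbf r$ is smooth, $\mathbf r(0,v)=0$, and $\mathbf r$ vanishes to second order at $v=0$. Therefore, at $(0,v)$,
\begin{equation}\label{dE}
\begin{gathered}
\partial_vE=q-p,\qquad\partial_v^2E=H',\qquad\partial_xE=q-p-Hv+O(h^2),\\
\partial_x\partial_vE=H'-H+O(h+h^2|H'|).
\end{gathered}
\end{equation}

In the main formula of this section, $B$ is chosen so that the differential of $x\mapsto\exp_x(v+Bx)$ is unitary up to $O(h^2)$.

\begin{proposition}\label{key}
Let $U=\Id+S$ be unitary and let $B=S+\Omega(v)U$. Then at $(0,v)$,
\[
\begin{split}
L_BE={}&\cB(U^TX'U)+\sum_\alpha G_\alpha X^J_{\alpha\alpha}|S_\alpha|^2\\
&-\langle G,\chi_\vp\rangle E-\langle G,D_vb^\gamma\rangle(q-p)_\gamma+\mathcal R,
\end{split}
\]
where $\chi_\vp$ is evaluated at $x_0$, and
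\[
\begin{split}
|\mathcal R|\le{}&C(h+|q-p|)+C\sum_\alpha G_\alpha\left(h^2+h^2|H'U_\alpha|+h^3|H'|\right)\\
&+C\sum_\alpha G_\alpha\left((h+|q-p|+h|H_\alpha|)|S_\alpha|+|S_\alpha|^2\right).
\end{split}
\]
\end{proposition}

\begin{proof}
We write $\approx$ for equality up to terms that contribute to $\mathcal R$. Let $\xi=\partial_\alpha$. Since $\xi+B\xi+\partial_x\mathbf r\,\xi=e(v)U_\alpha+O(h^2)$, we have
\[
\begin{split}
D^2E[(\xi,B\xi)]={}&H'[e(v)U_\alpha+O(h^2)]+O(h^2+h|B_\alpha|)\\
&-H[\xi]-2H_\alpha\cdot B_\alpha-D_v\vp_{\alpha\alpha}\\
\approx{}&(X'-P')[U_\alpha]-(X-P)[\xi]\\
&-2H_\alpha\cdot S_\alpha-2H_\alpha\cdot\Omega(v)_\alpha-D_v\vp_{\alpha\alpha}.
\end{split}
\]
By Taylor's formula,
\begin{equation}\label{taylor}
P'-P=b^\gamma(0)(q-p)_\gamma+(D_vb^\gamma)q_\gamma+\chi_x\cdot v+\chi_\vp(p\cdot v+E)+O(h^2).
\end{equation}
In particular $|P'-P|\le C(h+|q-p|)$, so $P'[U_\alpha]\approx P'[\xi]+2P_\alpha\cdot S_\alpha$. Multiply by $G_\alpha$, sum over $\alpha$, and add $\mathbf d\cdot\partial_xE$. Using \eqref{diff}, \eqref{dE} and \eqref{taylor}, we obtain
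\[
\begin{split}
L_BE\approx{}&\langle G,U^TX'U-X\rangle-2\sum_\alpha G_\alpha X_\alpha\cdot S_\alpha\\
&-\langle G,\chi_\vp\rangle E-\langle G,D_vb^\gamma\rangle(q-p)_\gamma .
\end{split}
\]
By \eqref{eq2}, $\Phi(U^TX'U)-\Phi(X)=O(h+|q-p|)$. So the first term is $\approx\cB(U^TX'U)$. The second term is $-2\tr(XSG)$. Since $SG$ commutes with $J$, we may replace $X$ here by the diagonal matrix $X^J$. Finally $-2S_{\alpha\alpha}=|S_\alpha|^2$, because $|U_\alpha|=1$.
\end{proof}

\section{Estimate of $Z$}

For $0<s<1$, put $\vartheta=s(1-s)$ and
\[
Z(x,v,s)=(1-s)E(x,sv)+sE(x,-(1-s)v).
\]
This is the height above $\vp(x)$ of a chord of $\vp$. Put also
\[
t=t(\ell)=N^{-1}\max\{\ell+3\log N,\ \log N\}.
\]

\begin{proposition}\label{three}
There are uniform constants $\beta\in(1,2]$ and $K$ such that, for large $N$,
\[
Z(x,v,s)\le K\sqrt\vartheta\,|v|\,t^\beta\qquad\text{for all }x,\ v\ne0,\ s.
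\]
\end{proposition}

The point is that $\beta>1$. Until the end of the proof, the constants do not depend on $\beta\in(1,2]$ or on the large number $K$. Suppose that the inequality fails, and consider, where $Z>0$,
\[
W=\log Z-\tfrac12\log\vartheta-\log|v|-\psi(\ell),\qquad\psi=\beta\log t .
\]
By \eqref{trivial}, $e^W\le\sqrt\vartheta\min\{e^\ell,C\}t^{-\beta}$. Also $t^{-\beta}\le N^2$. So on $\{e^W\ge K\}$ we have $\ell>-2\log N$, $t\le CK^{-1/2}\le1$ and $\vartheta\ge cN^{-4}$. Thus $W$ attains its maximum at a point $(x_0,v,s)$, near which it is smooth. We compute at this point. With $a=\psi'(\ell)=\beta/(Nt)$ and $h=|v|$, we have
\begin{equation}\label{a}
a\le\frac2{\log N},\qquad aN\ge c\sqrt K,\qquad\psi''=-\frac{a^2}\beta,\qquad h\le e^N\rho\le\frac{e^{C_AN}}\Lambda .
\end{equation}

\begin{lemma}\label{ratio}
We have $\vartheta\ge c$.
\end{lemma}

\begin{proof}
By symmetry we may assume $s\ge\frac12$. Let $m=e^Wt^\beta$, so that $m\ge N^{-2}\ge h$. For $0<\lambda\le1$, the value of $e^W$ at $(x_0,(1+\lambda)w,(1+\lambda)^{-1})$ is
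\[
\frac{\sqrt\lambda}{1+\lambda}\,\frac{f_\lambda(w)}{|w|\,\tilde t^\beta},
\]
where $\tilde t$ is the value of $t$ there. If $|w|\le2h$, then $\tilde t\le2t$. So maximality gives $f_\lambda(w)\le8\lambda^{-1/2}m|w|$. By Lemma \ref{mean}, $\avg_r|f_\lambda|\le C\lambda^{-1/2}mr$ for $r\le2h$. Now
\[
f_{\lambda^3}(w)=f_\lambda(w)-\lambda^{-1}f_\lambda(-\lambda w)+\lambda^{-2}f_\lambda(\lambda^2w).
\]
Hence $\avg_{2h}|f_{\lambda^3}|\le C\lambda^{-1/2}mh$, and Lemma \ref{mean} gives $f_{\lambda^3}(sv)\le C\lambda^{-1/2}mh$. Choose $\lambda^3=(1-s)/s$. Then $f_{\lambda^3}(sv)=\lambda^{-3/2}mh$, so $\lambda\ge c$.
\end{proof}

Let $q_\pm$, $H_\pm$, $X_\pm$, $P_\pm$ be the values of $D\vp$, $D^2\vp$, $X(x)$, $P(x)$ at $v_+=sv$ and $v_-=-(1-s)v$. Put
\[
\Theta=\frac Zh,\qquad\mu=\frac Z{h^2},\qquad V=H_+-H_-,\qquad\Sigma=sH_++(1-s)H_- .
\]
By Lemma \ref{ratio}, $cN^{-2}\le\Theta\le C$. Since $\Lambda$ is large, \eqref{crude} and \eqref{a} give
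\begin{equation}\label{small}
h+h^2|H_\pm|\le\Theta,\qquad\text{and in particular }\mu\ge1 .
\end{equation}
The equations $dW=0$ read
\begin{equation}\label{first3}
\vartheta(q_+-q_-)=(1+a)\mu v,\qquad\frac{\partial_sZ}Z=\frac{1-2s}{2\vartheta},\qquad z:=\frac{\partial_xZ}Z=-aND\Psi .
\end{equation}
By \eqref{dE}, $\partial_xZ=(1-s)q_++sq_--p+O(h^2)$. Hence
\begin{equation}\label{qp}
|q_\pm-p|\le C\Theta+Z|z| .
\end{equation}

\begin{lemma}\label{second}
We have $|\Sigma|+|X_\pm^J|\le C\mu$, $X_+-X_-=V+O(\Theta)$, and
\begin{equation}\label{ends}
\vartheta(H_++H_-)[v]\le(1+Ca)Z.
\end{equation}
Moreover, the Hessian of $W$ in the variables $(v/h,s)$ is uniformly bounded.
\end{lemma}

\begin{proof}
By \eqref{small},
\[
X_\pm=H_\pm+\Omega(v_\pm)^TH_\pm+H_\pm\Omega(v_\pm)+P_\pm+O(\Theta).
\]
Thus $0<\tr X_\pm=\tr H_\pm+O(1)$. On the other hand, $0\ge h^2\partial_v^2W=\vartheta\Sigma/\mu+O(1)$. These two facts give $|\Sigma|\le C\mu$ and $|X_\pm^J|\le C\tr X_\pm\le C\mu$. By \eqref{first3}, $|P_+-P_-|\le C\Theta$. Therefore
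\[
X_+-X_-=V+\Omega(v)^T\Sigma+\Sigma\,\Omega(v)+O(\Theta)=V+O(\Theta).
\]

Next we keep $v_-$ fixed and move $v_+$ to $rv$. The maximality of $W$ gives
\[
(1-s)E(x_0,rv)+rE(x_0,v_-)\le Z\,(r+1-s)\sqrt{r/s}\;e^{\psi(\ell+\log(r+1-s))-\psi(\ell)},
\]
with equality at $r=s$. Compare the second derivatives at $r=s$, and do the same for the other end. This yields
\[
\vartheta H_+[v]\le\Big(\frac34-\frac{1-s}{4s}+Ca\Big)Z,\qquad\vartheta H_-[v]\le\Big(\frac34-\frac s{4(1-s)}+Ca\Big)Z .
\]
Adding these proves \eqref{ends}. Together with $|\Sigma|\le C\mu$, they also show that $|H_\pm[v]|\le CZ$. Hence
\[
\partial_s^2Z=((1-s)H_++sH_-)[v]-2(q_+-q_-)\cdot v=O(Z).
\]
So $h^2\partial_v^2W$ and $\partial_s^2W$ are bounded. Since the Hessian is semidefinite, the mixed entries are bounded too.
\end{proof}

For the rest of the proof, $B$ is $\Omega(v)$ in the variable $v$ and $0$ in the variable $s$. Put $T=hD^B\partial_vW$ and $T'=D^B\partial_sW$. Our good terms are
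\[
\cG=\frac{\cB(X_+)+\cB(X_-)}Z+|T|_G^2+|T'|_G^2 .
\]

\begin{lemma}\label{gain}
If $N$ is large, then
\[
\frac{G_1}{h^2}+\frac1Z\le C\cG,\qquad|z|_G^2\le C(\cG+\cT).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{second}, the terms of $T$ and $T'$ that contain $B$ are $O(1)$. So \eqref{dE}, \eqref{small} and \eqref{first3} give
\begin{align}
T&=\frac\vartheta\Theta V-\Big(1+a-\frac a\beta\Big)\hat v\otimes z+O(1),\label{T}\\
T'&=\frac{((1-s)H_++sH_-)v-(q_+-q_-)}Z-\frac{1-2s}{2\vartheta}z+O(1).\notag
\end{align}
Since $G$ commutes with $J$, we have $|T^J|_G\le|T|_G$ and $|(\hat v\otimes z)^J|^2_G=\frac12|z|_G^2$. The same holds for the Euclidean norms. Taking the $J$-linear part of \eqref{T} and using Lemma \ref{second}, we get
\begin{equation}\label{z}
|z|\le C(|T|+h^{-1}),\qquad|z|_G^2\le C\Big(|T|_G^2+\cT+\frac{|X_+^J|_G^2+|X_-^J|_G^2}{\Theta^2}\Big).
\end{equation}

Note that $(1-s)H_++sH_-=\frac12(H_++H_-)+\frac{1-2s}2V$. Hence $V$ and the main part of $z$ cancel in the combination
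\[
\begin{split}
&T'\cdot v-\frac{1-2s}{2\vartheta}\,\hat v\cdot Tv\\
&\qquad=\frac{\frac12(H_++H_-)[v]-(q_+-q_-)\cdot v}Z+O(ah|z|+h)\\
&\qquad\le-\frac1{2\vartheta}+C(a+ah|T|+h).
\end{split}
\]
In the last line we used \eqref{first3}, \eqref{ends} and \eqref{z}. As $a$ and $h$ are small, it follows that $h(|T|+|T'|)\ge c$. Thus $G_1h^{-2}\le C\cG$.

If $\tr X\ge2\tr X_+$, then $\cB(X_+)\ge c$ by Lemma \ref{basic}. Otherwise $|X^J|\le C\mu$, and \eqref{G1} gives $G_1h^{-2}\ge c/Z$. In both cases $1/Z\le C\cG$.

Finally, $\langle G,X_\pm\rangle\le\cB(X_\pm)+C$ by \eqref{eq2}. Since $\mu/\Theta^2=1/Z$, Lemma \ref{algebra} gives
\[
\frac{|X_\pm^J|_G^2}{\Theta^2}\le\frac CZ\left(\cB(X_\pm)+1+G_1\mu\right)\le C\cG .
\]
Inserting this in \eqref{z} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
Apply Proposition \ref{key} with $U=\Id$ at $v_+$ and $v_-$, and add the results with weights $1-s$ and $s$. Since $\Omega$ is linear, the sum is $L_BZ$. The terms containing $\chi_\vp$ and $b^\gamma$ add up to
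\[
-\langle G,\chi_\vp\rangle Z-\vartheta\langle G,D_vb^\gamma\rangle(q_+-q_-)_\gamma=O(Z\cT).
\]
By Lemma \ref{second} and \eqref{T},
\[
|(H_\pm)_\alpha|\le C\mu+|V_\alpha|\le C\mu(1+|T_\alpha|+|z_\alpha|).
\]
Together with \eqref{small} and \eqref{qp}, this gives
\[
\frac{L_BZ}Z\ge c\,\frac{\cB(X_+)+\cB(X_-)}Z-C(h^{-1}+|z|)-C\sqrt\cT(|T|_G+|z|_G)-C\cT .
\]
Next,
\[
L_BW=\frac{L_BZ}Z-|D^B\log Z|_G^2+\frac{a^2}\beta|D^B\ell|_G^2-(1+a)L_B\log|v|+aNL\Psi .
\]
By \eqref{logv} and \eqref{first3}, both $D^B\log Z$ and $aD^B\ell$ equal $z+O(1)$, and $L_B\log|v|=O(\cT)$. Lemmas \ref{vary} and \ref{second} give $0\ge L_BW+c(|T|_G^2+|T'|_G^2)$. Altogether,
\[
0\ge c\,\cG+aNL\Psi-(\beta-1)|z|_G^2-C(h^{-1}+|z|)-C\sqrt\cT(|T|_G+|z|_G)-C\cT .
\]
By Lemmas \ref{gain} and \ref{basic},
\[
h^{-1}+|z|\le CG_1^{-1/2}(\cG+\cT)^{1/2}\le C(\cQ+\cT)^{1/2}(\cG+\cT)^{1/2}.
\]
We now fix $\beta>1$ close to $1$. Lemma \ref{gain}, the Cauchy-Schwarz inequality and Lemma \ref{weight} then yield
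\[
0\ge c\,\cG+(aN-C)(\cQ+\cT)-C_AN .
\]
By \eqref{a}, we can fix $K$ so large that $aN\ge C$. Then $c/h\le c/Z\le\cG\le C_AN$. This contradicts \eqref{a}, since $\Lambda$ is large.
\end{proof}

From now on $\ve=(\beta-1)/6$. Summing over dyadic scales, we return from $Z$ to $E$.

\begin{corollary}\label{slope}
For large $N$, we have $E(x,v)\le CN^{-1-3\ve}|v|$ whenever $\ell(x,v)\le2N^\ve$.
\end{corollary}

\begin{proof}
Fix $x_0$, write $E=E(x_0,\cdot)$, and let $r\le2e^{2N^\ve}\rho(x_0)$. For $|w|\le r$, Proposition \ref{three} with $s=\frac23$ gives
\[
E(w)+2E(-w/2)\le CN^{(\ve-1)\beta}r\le CN^{-1-4\ve}r .
\]
Put $m(r)=r^{-1}\avg_rE^+$. By the first inequality of Lemma \ref{mean},
\[
m(r)\le m(r/2)+CN^{-1-4\ve}+Cr .
\]
After at most $CN^\ve$ halvings the radius is below $N^{-2}\rho$, where $m\le N^{-2}$ by \eqref{trivial}. Hence $m(r)\le CN^{-1-3\ve}$. The second inequality of Lemma \ref{mean} finishes the proof.
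\end{proof}

\section{Estimate of $E$}

We shall use one test function twice, with different parameters. Let $R\ge1$, $0<\tau\le\delta$ and $r(x)=R\rho(x)$. Assume that
\begin{equation}\label{hyp}
r(x)\le\tau,\qquad E(x,w)\le\tau|w|\quad\text{for all }x\text{ and }|w|\le2r(x).
\end{equation}
For such $(x,w)$, put
\[
\zeta(x,w)=\frac{E(x,w)}{\tau r(x)}-\frac{|w|^2}{r(x)^2}\le\frac{|w|}r-\frac{|w|^2}{r^2}\le\frac14 .
\]
Given a continuous function $\psi$ on $\mathbb R$, define, where $E(x,v)>0$,
\[
W(x,v)=\log\frac{E(x,v)}{|v|}-\psi(\ell(x,v)),\qquad\hat W(x,v,w)=W(x,v)+\delta e^{\zeta(x,w)} .
\]

\begin{proposition}\label{two}
There are uniform constants $A$ and $C_1$ with the following property. The function $\hat W$ cannot attain its maximum at a point $(x_0,v,w)$ such that $\psi$ is smooth near $\ell=\ell(x_0,v)$ and, with $a=\psi'(\ell)$,
\begin{enumerate}[\rm(i)]
\item $0\le-\psi''(\ell)\le a\le1$ and $aN\ge C_1$;
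\item $C_1N^2\tau^2\le\delta\le C_1^{-1}\left(a/N-\psi''(\ell)\right)$;
\item $|v|^2/r(x_0)\le E(x_0,v)\le(1-a)^2\tau|v|$.
\end{enumerate}
\end{proposition}

Suppose that $(x_0,v,w)$ is such a maximum point. Write
\[
h=|v|,\qquad\Theta=\frac{E(x_0,v)}h,\qquad\mu=\frac{E(x_0,v)}{h^2},\qquad\nu=\frac\tau{r(x_0)} .
\]
The assumptions give
\begin{equation}\label{sizes}
1\le\nu\le\tau\mu,\qquad h\le\Theta\le\tau\le\delta\le\frac{2a}{C_1},\qquad N\tau\le\frac2{C_1}.
\end{equation}
We choose $C_1$ after $A$. So any quantity of the form $C_A(N\tau+\delta)$ may be assumed as small as we wish.

We begin with the term containing $\zeta$. Let $m_\alpha=\max\{|H\partial_\alpha|,|HJ\partial_\alpha|\}$. For a uniform constant $C_2\ge1$ fixed in the next proof, put
\[
I=\{\alpha:m_\alpha\le2C_2\nu\},\qquad\cQ'=\sum_{\alpha\notin I}G_\alpha m_\alpha^2 .
\]
The orthogonal projection $\Pi$ onto the span of $\{\partial_\alpha\}_{\alpha\in I}$ commutes with $J$.

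\begin{lemma}\label{zeta}
At $(x_0,w)$ we have $|\partial_\alpha\zeta|\le C(\nu+|H_\alpha|)/\tau$. Moreover, for some $B'$,
\[
L_{B'}e^\zeta\ge\frac c{\tau^2}\cQ'+\frac12|\partial_x\zeta|_G^2-C\left(N^2|D\Psi|_G^2+N|L\Psi|+\mu+\cT\right).
\]
\end{lemma}

\begin{proof}
In this proof $q$ and $H'$ refer to the point $w$. Write $\zeta=\zeta_1-\zeta_2$, with $\zeta_2=|w|^2/r^2$. Since $w$ maximizes $\zeta(x_0,\cdot)$ and $\zeta(x_0,0)=0$, we have $|w|\le r$ and $0\le\zeta_2\le\zeta_1\le1$. In particular $w$ is an interior maximum. So $q-p=2\nu w$ and $H'\le2\nu\,\Id$, and \eqref{onesided} gives $|H'|\le C\nu$. Since $D\log r=ND\Psi$, we have
\[
\partial_x\zeta=\frac{q-p-Hw+O(r^2)}{\tau r}-(\zeta_1-2\zeta_2)ND\Psi .
\]
By Lemma \ref{weight}, this proves the first assertion.

Take $B=\Omega(w)$. Proposition \ref{key} with $U=\Id$ gives $L_BE\ge-C\tau r\cT-C\tau$. We have $D^B\zeta_2=-2\zeta_2ND\Psi+O(1)$, $D^B\zeta_1=\partial_x\zeta+D^B\zeta_2$, and
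\begin{gather*}
L_B\zeta_1=\frac{L_BE}{\tau r}-2N\sum_\alpha G_\alpha(D^B\zeta_1)_\alpha\Psi_\alpha-\zeta_1\left(NL\Psi+N^2|D\Psi|_G^2\right),\\
|L_B\zeta_2|\le C\left(N^2|D\Psi|_G^2+N|L\Psi|+\cT\right).
\end{gather*}
As $1/r\le\mu$, it follows that
\[
L_B\zeta\ge-\tfrac12|\partial_x\zeta|_G^2-C\left(N^2|D\Psi|_G^2+N|L\Psi|+\mu+\cT\right).
\]
Next, $|\partial_w^2\zeta|\le C/r^2$. By \eqref{dE}, the $\alpha$-th column of $\tau rD^B\partial_w\zeta$ is $-H_\alpha+O(\nu+N\tau|\Psi_\alpha|)$. Its length is at least $\frac12(|H_\alpha|-C_2\nu)$ for a uniform $C_2$. So Lemma \ref{vary} provides $B'$ with $L_{B'}\zeta\ge L_B\zeta+c\cQ'/\tau^2$. Finally $L_{B'}e^\zeta=e^\zeta(L_{B'}\zeta+|\partial_x\zeta|_G^2)$, because $\partial_w\zeta=0$.
\end{proof}

From now on $E$, $q$ and $H'$ refer to the point $v$. The conditions $\partial_vW=0$ and $\partial_v^2W\le0$, together with \eqref{onesided} and (i), give
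\begin{equation}\label{atv}
\begin{gathered}
q-p=(1+a)\mu v,\qquad H'[\hat v]\le a(1+a)\mu,\\
|H'|\le C\mu,\qquad|\partial_v^2W|\le Ch^{-2}.
\end{gathered}
\end{equation}
The condition $\partial_x\hat W=0$ reads
\begin{equation}\label{atx}
\partial_x\log E=-aND\Psi-\delta e^\zeta\partial_x\zeta .
\end{equation}
By Lemmas \ref{weight} and \ref{zeta}, there is a small $\kappa=C_A(N\tau+\delta)\ge\tau$ such that
\begin{equation}\label{kappa}
|\partial_\alpha\log E|+N|\Psi_\alpha|\le\frac\kappa\tau(\nu+|H_\alpha|).
\end{equation}
On the other hand, \eqref{dE} and \eqref{atv} give
\begin{equation}\label{eigen}
(1+a)\mu\hat v-H\hat v=\Theta\,\partial_x\log E+O(h).
\end{equation}
Hence $\mu|\hat v_\alpha|\le C(\nu+|H_\alpha|)$. By \eqref{sizes} and \eqref{G1}, we conclude that
\begin{equation}\label{large}
|\Pi\hat v|\le C\delta,\qquad|H|\ge c\mu,\qquad\cQ\ge c\mu\ge c/\tau .
\end{equation}

We collect the error terms in
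\[
\cE=\cT+aN\sqrt\cT\,|D\Psi|_G+\delta N^2|D\Psi|_G^2+C_AN^2\cQ' ,
\]
with a sufficiently large $C_A$. It is essential that the term $N^2|D\Psi|_G^2$ appears here only with the small factor $\delta$.

\begin{lemma}\label{rotate}
There is a matrix $B$ with $|B|\le C\Theta$ such that
\[
L_BW\ge aNL\Psi+\frac{|\psi''|}8N^2|D\Psi|_G^2-C\delta^2|\partial_x\zeta|_G^2-\frac Ch-C\cE .
\]
\end{lemma}

\begin{proof}
Put
\[
y=\frac{aN}{1+a}\Pi D\Psi,\qquad v'=v-\Pi v,\qquad Y=v'\otimes y+Jv'\otimes Jy .
\]
The matrix $Y$ commutes with $J$, so $U=\exp(Y-Y^T)$ is unitary. Let $S=U-\Id$ and $B=S+\Omega(v)U$. We have $|y|\le C_AN\nu$, and so $h|y|\le C_AN\tau\Theta\le\Theta\le\delta$. Thus $|B|\le C\Theta$ and $S=(\Id+O(\delta))(Y-Y^T)$. Note that $Y^T\Pi=0$. Let $y^*_\alpha=(y_\alpha^2+(Jy)_\alpha^2)^{1/2}$. By \eqref{large}, for $\alpha\in I$,
\begin{equation}\label{inI}
|S_\alpha|\le Chy_\alpha^*,\qquad h^{-1}B_\alpha=y_\alpha\hat v+(Jy)_\alpha J\hat v+O(1+\delta y_\alpha^*).
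\end{equation}
For $\alpha\notin I$ we have $1\le\nu\le m_\alpha$, and we only use
\begin{equation}\label{notI}
h^{-1}(|S_\alpha|+|B_\alpha|)\le C_AN\nu,\qquad|\Psi_\alpha|\le C_Am_\alpha .
\end{equation}

We estimate the terms of
\[
L_BW=\frac{L_BE}E-(1+a)L_B\log|v|-|D^B\log E|_G^2+|\psi''|\,|D^B\ell|_G^2+aNL\Psi
\]
one at a time. Since $|X^J_{\alpha\alpha}|\le m_\alpha+C$, Proposition \ref{key} and \eqref{atv} give
\[
\frac{L_BE}E\ge-\frac Ch-C\cT-C\sum_\alpha G_\alpha\left(\Big(1+\frac{m_\alpha}\mu\Big)\frac{|S_\alpha|}h+\frac{1+m_\alpha}\mu\,\frac{|S_\alpha|^2}{h^2}\right).
\]
For $\alpha\in I$ we have $(1+m_\alpha)/\mu\le C\delta$. So this part of the sum is at most $C\sqrt\cT|y|_G+C\delta|y|_G^2$. By \eqref{notI} and $\nu\le\mu$, the other part is at most $C_AN^2\cQ'$. Hence $L_BE/E\ge-C/h-C\cE$.

In \eqref{logv}, the main terms of \eqref{inI} contribute $\sum_{\alpha\in I}G_\alpha((Jy)_\alpha^2-y_\alpha^2)=0$. Hence $L_B\log|v|\le C\cE$. In the same way,
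\[
D^B\log|v|=\frac{aN}{1+a}D\Psi+\xi,\qquad|\xi|_G^2\le C\cE .
\]
By \eqref{atv} and \eqref{atx}, it follows that
\[
D^B\log E=(1+a)\xi-\delta e^\zeta\partial_x\zeta,\qquad D^B\ell=\xi-\frac N{1+a}D\Psi .
\]
Since $a\le1$ and $|\psi''|\le1$, the lemma follows.
\end{proof}

The term $C/h$ is present because we use only the $C^1$ norm of $F$. It is absorbed by the following lemma.

\begin{lemma}\label{strict}
For this $B$, the matrix $T=hD^B\partial_vW$ satisfies $|T|_G^2\ge c/(\tau h)$.
\end{lemma}

\begin{proof}
By \eqref{dE} and \eqref{atv},
\[
\Theta T=H'-H+O\left(\Theta|\partial_x\log E|+\Theta N|D\Psi|+\Theta\mu\right).
\]
By (iii), \eqref{kappa} and \eqref{large}, the error here is $O(\kappa(1-a)|H|)$. So is the right hand side of \eqref{eigen}. Thus \eqref{atv} and \eqref{eigen} give
\[
|H-H'|\ge(H-H')[\hat v]\ge(1-a)(\mu-C\kappa|H|).
\]
We also have $|H-H'|\ge|H|-C\mu$. Since $\kappa$ is small, these two inequalities imply $|H-H'|\ge c(1-a)|H|$, and then $\Theta|T|\ge c(1-a)|H|$. By \eqref{G1}, \eqref{large} and (iii),
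\[
|T|_G^2\ge\frac{c(1-a)^2G_1|H|^2}{\Theta^2}\ge\frac{c(1-a)^2\mu}{\Theta^2}=\frac{c(1-a)^2}{\Theta h}\ge\frac c{\tau h}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
By the maximality of $\hat W$, Lemma \ref{vary} and \eqref{atv},
\[
0\ge L_BW+c|T|_G^2+\delta L_{B'}e^\zeta .
\]
Insert Lemmas \ref{zeta}, \ref{rotate} and \ref{strict}. As $\tau$ and $\delta$ are small, the terms with $1/h$ and $|\partial_x\zeta|^2_G$ can be dropped. We obtain
\[
\mathcal P:=aNL\Psi+\frac{|\psi''|}8N^2|D\Psi|_G^2+\frac{c\delta}{\tau^2}\cQ'\le C\left(\cE+\delta N|L\Psi|+\mu\right).
\]
By \eqref{large}, $\cQ$ is large compared with $C_A$. So Lemma \ref{weight} gives
\[
L\Psi\ge\tfrac12\cQ+\cT+\sqrt{A\cT}\,|D\Psi|_G>0,\qquad|D\Psi|_G^2\le C_AL\Psi .
\]
In particular $\mathcal P>0$ and $aN\sqrt\cT|D\Psi|_G\le A^{-1/2}\mathcal P$. By (i), (ii), \eqref{sizes} and \eqref{large}, each of
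\[
\cT,\qquad\mu,\qquad\delta NL\Psi,\qquad\delta N^2|D\Psi|_G^2,\qquad N^2\cQ'
\]
is at most $C_AC_1^{-1}\mathcal P$. Therefore $1\le CA^{-1/2}+C_AC_1^{-1}$. This is false if we choose first $A$ and then $C_1$ large.
\end{proof}

The constant $A$ is now fixed. The first application of Proposition \ref{two} improves the exponent in Corollary \ref{slope}.

\begin{lemma}\label{boost}
For large $N$, we have $E(x,v)\le N^{-5/2}|v|$ whenever $\ell(x,v)\le\log N$.
\end{lemma}

\begin{proof}
Take $\tau=N^{-1-2\ve}$, $\delta=N^{-3\ve}$, $R=e^{N^\ve}$ and
\[
\psi(\ell)=\frac4\ve\log\max\{\ell+4\log N,\ \log N\}.
\]
Then \eqref{hyp} holds by Corollary \ref{slope}. Suppose that the set $\{\hat W\ge1-3\log N\}$ is not empty. On it, $E/|v|>N^{-3}$ and $\psi(\ell)\le3\log N+C$. By \eqref{trivial}, this implies
\[
\log N<\ell+4\log N\le\tfrac12N^\ve .
\]
So $\hat W$ attains its maximum in this set. There, $N^{-\ve}\le a\le\frac12$ and $N^{-2\ve}\le-\psi''\le a$. Since $N^2\tau^2=N^{-4\ve}$, conditions (i) and (ii) hold. Condition (iii) holds as well, because $E\le\tau|v|/4$ by Corollary \ref{slope}, and $rE/|v|^2\ge Re^{-\ell}N^{-3}\ge1$. This contradicts Proposition \ref{two}.

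Hence $E\le eN^{-3}e^{\psi(\ell)}|v|$ everywhere. For $\ell\le\log N$ we have $e^{\psi(\ell)}\le(5\log N)^{4/\ve}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\tau=N^{-2}$, $\delta=N^{-3/2}$, $R=N/2$ and
\[
\psi(\ell)=\gamma\ell-5\log(1+e^{\ell/20}),\qquad\tfrac34\le\gamma<1 .
\]
Then \eqref{hyp} holds by Lemma \ref{boost}. We have
\[
0\le-\psi''\le\tfrac12\le\psi',\qquad1-\psi'\ge\tfrac18\min\{1,e^{\ell/20}\}.
\]
So (i) and (ii) hold for all $\ell$ when $N$ is large, independently of $\gamma$.

By the definition of $\Lambda$, there is a point at which $E\ge\frac12e^\ell|v|$. Choose $\gamma$ so close to $1$ that $\hat W>-1$ there. By \eqref{trivial}, $\hat W\to-\infty$ as $\ell\to\pm\infty$. So $\hat W$ attains its maximum, and at the maximum point
\[
\log(E/|v|)\ge\psi(\ell)-2 .
\]
Since $E\le C|v|$, this gives $\ell\le C\le\log N$. It then gives
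\[
\frac{rE}{|v|^2}\ge Re^{\psi(\ell)-\ell-2}\ge cN\ge1 ,
\]
with constants independent of $\gamma$. By \eqref{trivial} and Lemma \ref{boost},
\[
\frac E{|v|}\le\min\{e^\ell,N^{-5/2}\}\le N^{-9/4}\min\{1,e^{\ell/10}\}\le(1-\psi')^2\tau .
\]
Thus (iii) holds, contrary to Proposition \ref{two}.

All the lower bounds imposed on $N$ were uniform, so we can fix a uniform $N$ that satisfies them. The contradiction shows that $\Lambda\le C$. The theorem now follows from \eqref{crude}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{real}]
Let $\mathcal O$ be the orthonormal frame bundle of $M'$, and let $n=\dim\mathcal O$. It has a global frame $Y_1,\dots,Y_n$, in which the first $m$ fields are the standard horizontal fields and the others are vertical. On $M=\mathcal O\times T^n$, declare the fields $Y_i$, $\partial/\partial\theta_i$ to be orthonormal, and put $JY_i=\partial/\partial\theta_i$.

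Lift $u$ to $M$ and let $\vp=2u$. For $i,j\le m$, the functions $Y_iY_ju$ are the components of $\nabla^2u$. For $j>m$ they vanish, and for $i>m$ they equal $[Y_i,Y_j]u$. Hence there is a map $\Xi$, depending only on $(M',g')$, such that $\ddbar\vp+\Xi(d\vp)$ has the matrix $\nabla^2u\oplus0$. Adding zero eigenvalues does not change any $\sigma_j$. So $\vp$ solves an equation of the form \eqref{eq}, with $\chi\oplus0$ in place of $\chi$. Since $k\le m$, the eigenvalues of $\Id_m\oplus0$ lie in the open cone $\Gamma_k$. Thus $\chi\oplus0$ satisfies the assumption of Theorem \ref{main} with a smaller $\ve_0$, and the corollary follows.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{algebra}. The constants depend only on $n$.

\begin{lemma}\label{app}
If $\lambda\in\Gamma_k$ and $\lambda_1$ is its largest entry, then
\[
\sum_{i\ge2}\sigma_{k-1}(\lambda|i)\lambda_i^2\le C_3\,\sigma_{k-1}(\lambda|1)\lambda_1^2 .
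\]
\end{lemma}

\begin{proof}
Let $\lambda'=(\lambda|1)\in\Gamma_{k-1}$, and recall that $|\lambda|\le n\lambda_1$. Since $\sigma_k(\lambda)>0$, we have $-\sigma_k(\lambda')<\lambda_1\sigma_{k-1}(\lambda')$. Hence
\[
\sum_{i\ge2}\sigma_{k-2}(\lambda'|i)\lambda_i^2=\sigma_1(\lambda')\sigma_{k-1}(\lambda')-k\sigma_k(\lambda')\le C\lambda_1\sigma_{k-1}(\lambda').
\]
It remains to use $\sigma_{k-1}(\lambda|i)=\sigma_{k-1}(\lambda')+(\lambda_1-\lambda_i)\sigma_{k-2}(\lambda'|i)$ and $\sigma_{k-2}(\lambda'|i)>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{algebra}]
We may assume that $Y=Y^J$ and, by homogeneity, that $\lambda=\eta(Y)$ satisfies $1=\lambda_1\ge\dots\ge\lambda_n$. For $0\le t\le t_0=1/(2C_3+2n)$, put
\[
\lambda_1(t)=\frac1{1-C_3t},\qquad\lambda_i(t)=\frac{\lambda_i}{1+t\lambda_i}\quad(i\ge2).
\]
Then $\dot\lambda_1=C_3\lambda_1^2$, $\dot\lambda_i=-\lambda_i^2$, and $\lambda_1(t)$ remains the largest entry. By Lemma \ref{app}, $\sigma_k(\lambda(t))$ does not decrease as long as $\lambda(t)\in\Gamma_k$. Therefore $\lambda(t_0)\in\Gamma_k$.

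Let $\xi_i=\lambda_i-\frac12t_0\lambda_i^2$, so that $\xi_1\ge\dots\ge\xi_n$. We have $\xi_1+2\ge\lambda_1(t_0)$, and $\xi_i\ge\lambda_i(t_0)$ for $i\ge2$. Hence $(\xi_1+2,\xi_2,\dots,\xi_n)\in\Gamma_k$. The trace of a product of two symmetric matrices is at least the sum of the products of their eigenvalues taken in opposite orders. So
\[
\langle G,Y\rangle-\tfrac12t_0|Y|_G^2=\langle G,Y-\tfrac12t_0Y^2\rangle\ge2\sum_iG_{2i}\xi_i\ge-4G_1 .
\]
Since $1\le|Y|\le C$, this proves the lemma.
\end{proof}

\end{document}
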